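# Bernstein–von Mises theorems and Hölder stability for the wave equation in non-trapping media

Claude

*Autonomous unpublished manuscript*

**Abstract.** The recovery of the coefficient $f=c^{-2}$ in the wave equation
$$f\,\partial_t^2u-\Delta u=\text{source}\quad\text{on }\mathbb R^d,\ d\ge2,$$
from sources and receivers on a surface surrounding the medium is studied. The true speed $c$ is assumed smooth and non-trapping, and its rays may form arbitrary caustics and loops. The Fisher information is shown to dominate a negative Sobolev norm. This yields Hölder stability of the inverse problem, also for the hyperbolic Dirichlet-to-Neumann map, without simplicity, fold or foliation hypotheses. For recordings in Gaussian noise, a Bernstein–von Mises theorem with efficient covariance is then proved in a Sobolev space of negative order. Posterior credible sets are consequently confidence sets in the small noise limit.

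**Contents.** 1. Introduction. 2. A statistical inverse problem for the wave equation. 3. Stability and posterior consistency. 4. Information geometry. 5. A Bernstein–von Mises theorem in $H^{-\alpha}$. 6. Proofs. 7. Appendix.

## 1. Introduction

In seismology and ultrasound imaging, the speed of sound in a medium is estimated by fitting the wave equation to recorded signals. This is known as full waveform inversion [29]. Its uncertainty is often reported through a Bayesian posterior distribution, or a Gaussian approximation of it [5]. One would like to know whether the resulting error bars are correct when the data come from a fixed medium.

For the Schrödinger equation, Nickl [16] answered the corresponding question by turning it into a PDE problem. The prior is confined to a set on which a stability estimate holds, and the Fisher information is inverted on smooth test functions. The inverse defines a Gaussian measure on a space of distributions, and the rescaled posterior converges to it in that space, following the weak-norm approach of [8]. This idea has since been applied to non-Abelian X-ray transforms [14] and parabolic equations [17]. The inversion step cannot be taken for granted: in Darcy's problem, smooth functionals can have zero information [18]. For travel time data in simple media, posterior consistency is proved in [27]. We know of no Bernstein–von Mises theorem for the speed in a multi-dimensional wave equation.

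The obstacle is an open stability problem. Boundary measurements determine the speed [4], but the estimates available in general geometry are of double logarithmic type [6]. Hölder stability is known for simple metrics [3, 24], for certain fold caustics [1], and under a convex foliation condition when $d\ge3$ [26]. These results pass through travel times or the geodesic X-ray transform. In two dimensions, that transform has no Sobolev stability estimate once conjugate points appear [15], and an ordinary slow lens produces conjugate points. Exact controllability requires only that no ray be trapped, but the estimates obtained from it [12] have constants growing exponentially with the spatial frequency. To our knowledge it has remained open whether non-trapping alone gives Hölder stability.

This article shows that it does, and then carries out the programme of [16] in the same generality. Theorem 4 bounds the Fisher information from below by a negative Sobolev norm. Theorem 1 deduces global stability, Theorem 2 posterior contraction, and Theorem 6 the Bernstein–von Mises property.

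The lower bound uses reflected waves. A wave packet of frequency $\lambda$, paired with its time reversal, measures the medium at spatial frequency $2\lambda$. If the ray crosses itself, the crossing adds a second signal of the same strength. Such ambiguities are familiar from the microlocal theory of seismic imaging, where they are excluded by a travel time injectivity condition or treated generically [19, 22, 28]. Our observation is that a non-trapped ray crosses itself at a non-zero angle, so the second signal involves only spatial frequencies at most $2q\lambda$, for a fixed $q<1$. The problem is therefore triangular in frequency, and a large polynomial weight makes the second signal negligible. Recovering a medium from low frequencies upwards is an idea from numerical inverse scattering [9]. We also borrow the use of harmonic functions from [7, 12], and the passage from linear to non-linear stability from [25]. In the last statistical step we compare densities in growing dimension, as in [13], instead of Laplace transforms as in [16].

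In summary, caustics affect neither the polynomial stability of waveform inversion nor the asymptotic validity of its Bayesian error bars. The results concern a smooth true speed that is known near the acquisition surface. We do not treat trapping media, and we do not claim that our Sobolev exponent or contraction rate is optimal.

## 2. A statistical inverse problem for the wave equation

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded $C^\infty$-domain with boundary $\Sigma$. Let $\mathcal O$ be a non-empty open set with $\bar{\mathcal O}\subset\Omega$. A *coefficient* is a measurable function $f$ that is bounded above and below by positive constants and equals $1$ outside $\bar{\mathcal O}$.

Fix a real source pulse $w(t)=t_+^mw_0(t)$, where $m\ge d+2$ is an integer, $w_0\in C_c^\infty(\mathbb R)$ and $w_0(0)\neq0$. For $p\in\Sigma$, let $u_f(t,x;p)$ solve
$$f\,\partial_t^2u-\Delta u=w(t)\delta_p\ \text{ on }\mathbb R\times\mathbb R^d,\qquad u=0\ \text{ for }t<0.\tag{1}$$
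The wave $u_1$ in the homogeneous medium is known. Subtracting it gives the forward map
$$G(f)(t,p',p)=(u_f-u_1)(t,p';p),\qquad G(f)\in\mathbb H:=L^2((0,T)\times\Sigma\times\Sigma);$$
see Section 7.1. We observe
$$Y=G(f)+\varepsilon\mathbb W,\tag{2}$$
where $\mathbb W$ is Gaussian white noise on $\mathbb H$. The recording time $T$ is fixed and $\varepsilon\to0$. With log-likelihood $\ell(f)=\varepsilon^{-2}\big(\langle Y,G(f)\rangle_{\mathbb H}-\frac12\|G(f)\|_{\mathbb H}^2\big)$, a prior $\Pi$ gives the posterior $d\Pi(f|Y)\propto e^{\ell(f)}d\Pi(f)$.

The deterministic literature usually works with the Dirichlet-to-Neumann map. For smooth $g$ on $[0,T]\times\Sigma$ vanishing near $t=0$, solve $fu_{tt}=\Delta u$ in $\Omega$ with boundary value $g$ and zero initial data, and set $\Lambda_fg=\partial_nu$. Put $k=m+4$ and
$$\|\Lambda_f-\Lambda_{f_0}\|_*=\sup_{\|g\|_{C^k}\le1}\|(\Lambda_f-\Lambda_{f_0})g\|_{L^2((0,T)\times\Sigma)}.$$
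This norm is weaker than the $H^1\to L^2$ operator norm.

## 3. Stability and posterior consistency

### 3.1. Basic notation

We write $H^a=H^a(\mathbb R^d)$ and $\langle h,\psi\rangle=\int h\psi$, without complex conjugation. The Schwartz space is $\mathcal S$, and $L^\infty_{\mathcal O}$ consists of the bounded functions supported in $\bar{\mathcal O}$. A quantity is $O(\mu^{-\infty})$ if it is $O(\mu^{-n})$ for every $n$. The symbols $o_P,O_P$ refer to the law $P_{f_0}$ of (2) with $f=f_0$.

### 3.2. Rays and a stability theorem

For a smooth coefficient $f_0=c^{-2}$, the *rays* are the solutions of
$$\dot x=c^2\xi,\qquad\dot\xi=-\tfrac12|\xi|^2\nabla c^2,\qquad c(x)|\xi|=1.\tag{3}$$
Let $T_0$ be the supremum of all $t$ such that some ray has $x(0),x(t)\in\bar\Omega$.

**Condition A.** The coefficient $f_0$ is $C^\infty$ and non-trapping, meaning $T_0<\infty$. Moreover $T>2T_0$.

Throughout, $\mathcal K$ is a set of coefficients satisfying Condition A that is compact in $C^\infty(\bar\Omega)$. It may be a single coefficient. For $s>d/2$, $B>0$ and $0<f_{\min}<1$, let
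$$\mathcal F=\{\text{coefficients }f:\ f\ge f_{\min},\ \|f-1\|_{H^s}\le B\}.$$
No geometric condition is imposed on the elements of $\mathcal F$.

**Theorem 1.** *Let $\delta(f,f_0)$ denote either $\|G(f)-G(f_0)\|_{\mathbb H}$ or $\|\Lambda_f-\Lambda_{f_0}\|_*$. There is $\kappa>0$, independent of $s,B,f_{\min}$, with the following property. If $s>\kappa+d$, then for some $C$,*
$$\|f-f_0\|_{H^{-\kappa}}\le C\,\delta(f,f_0)\qquad\text{for all }f\in\mathcal F,\ f_0\in\mathcal K.\tag{4}$$
*Consequently $\|f-f_0\|_\infty\le C_\theta\,\delta(f,f_0)^\theta$ for every $0<\theta<(s-d/2)/(s+\kappa)$.*

The Hölder exponent approaches $1$ as $s\to\infty$. The same $\kappa$ is used in all statements below.

### 3.3. Construction of the prior

Take compactly supported $S$-regular Daubechies tensor wavelets, with $S\ge4s$ and $s>\kappa$. Let $V_J$ be the span of the level $J$ scaling functions supported in $\mathcal O$. These spaces increase with $J$, their union is uniformly dense in $C_c(\mathcal O)$, and $D:=\dim V_J\lesssim2^{Jd}$. The wavelet characterisation of Sobolev norms [11, Ch. 4] gives
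$$\|h\|_\infty\lesssim2^{J(\kappa+d/2)}\|h\|_{H^{-\kappa}},\qquad\|h\|_{H^s}\lesssim2^{J(s+\kappa)}\|h\|_{H^{-\kappa}},\qquad h\in V_J.\tag{5}$$

The prior $\Pi$ has Lebesgue density proportional to $e^{-\mathcal R(f)}$ on the convex body $\mathcal F_J=\mathcal F\cap(1+V_J)$. Here $\mathcal R$ is a fixed bounded, $H^s$-continuous function on $\mathcal F$. The choice $\mathcal R=0$ gives a uniform prior similar to that of [16]. The choice $\mathcal R(f)=\frac12\|f-1\|_{H^s}^2$ gives a conditioned Gaussian prior.

**Condition B.** We have $s\ge\kappa+2d$ and $2^J\simeq\varepsilon^{-1/(2s)}$. The true coefficient $f_0\in\mathcal K$ satisfies $f_0-1\in C_c^\infty(\mathcal O)$, $\min f_0>f_{\min}$ and $\|f_0-1\|_{H^s}<B$.

### 3.4. A contraction theorem in the uniform norm

**Theorem 2.** *Under Condition B, for $M$ large enough,*
$$\Pi\Big(\|f-f_0\|_\infty>M\varepsilon^{1-(\kappa+d)/(2s)}\log^2(1/\varepsilon)\,\Big|\,Y\Big)=o_P(1).$$

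## 4. Information geometry

### 4.1. Score operator and LAN expansion

The following estimates are proved in Section 7.1.

**Proposition 3.** *For each coefficient $f_0$ there is a linear map $\mathbb I=\mathbb I_{f_0}:L^\infty_{\mathcal O}\to\mathbb H$ such that*
$$\|G(f)-G(f_0)\|_{\mathbb H}\lesssim\|f-f_0\|_\infty,\qquad\|\mathbb Ih\|_{\mathbb H}\lesssim\|h\|_\infty,$$
$$\|G(f)-G(f_0)-\mathbb I(f-f_0)\|_{\mathbb H}\lesssim\|f-f_0\|_\infty^2.$$
*The constants depend on the coefficients $f,f_0$ only through their upper and lower bounds.*

Under $P_{f_0}$,
$$\ell(f)-\ell(f_0)=\frac1\varepsilon\mathbb W\big(G(f)-G(f_0)\big)-\frac1{2\varepsilon^2}\|G(f)-G(f_0)\|_{\mathbb H}^2.\tag{6}$$
Hence $\ell(f_0+\varepsilon h)-\ell(f_0)=\mathbb W(\mathbb Ih)-\frac12\|\mathbb Ih\|_{\mathbb H}^2+o_P(1)$. The model is thus locally asymptotically normal (LAN) with norm $\|\mathbb Ih\|_{\mathbb H}$.

### 4.2. Information bounds for linear functionals

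The information bound for estimating $\langle f,\psi\rangle$ is the supremum of the Cramér–Rao bounds over one-dimensional submodels (see the appendix of [16]):
$$\mathcal V(\psi)=\sup_{0\ne h\in C_c^\infty(\mathcal O)}\frac{\langle h,\psi\rangle^2}{\|\mathbb Ih\|_{\mathbb H}^2}.$$
In [16] an explicit formula shows that this is finite. Here that role is played by the next theorem, our main analytic result.

**Theorem 4.** *There are $\kappa,C$ such that $\|h\|_{H^{-\kappa}}\le C\|\mathbb I_{f_0}h\|_{\mathbb H}$ for all $f_0\in\mathcal K$ and $h\in L^\infty_{\mathcal O}$. In particular $\mathcal V(\psi)\le C^2\|\psi\|_{H^\kappa}^2$.*

### 4.3. The limiting Gaussian measure

Choose $e_1,e_2,\dots$ such that the $\mathbb Ie_j$ are orthonormal and, for every $J$, the first $\dim V_J$ vectors span $V_J$. With independent standard normal variables $Z_j$, put $X_J=\sum_{j\le D}Z_je_j$. Its covariance is the inverse of the Fisher information matrix on $V_J$.

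**Proposition 5.** *If $\alpha>\kappa+d/2$, then $X_J$ converges in mean square in $H^{-\alpha}$ to a centred Gaussian variable $X$. Moreover $\operatorname{Var}\langle X,\psi\rangle=\mathcal V(\psi)$ for $\psi\in H^\alpha$.*

*Proof.* Since $\mathbb I$ is continuous for the uniform norm, the supremum defining $\mathcal V$ can be taken over $\bigcup_JV_J$. Thus $\mathcal V(\psi)=\sum_j\langle e_j,\psi\rangle^2$. Apply Theorem 4 to the real and imaginary parts of $e^{i\eta\cdot x}$, cut off smoothly outside $\bar{\mathcal O}$. This gives $\sum_j|\hat e_j(\eta)|^2\lesssim(1+|\eta|)^{2\kappa}$, so $\sum_j\|e_j\|_{H^{-\alpha}}^2<\infty$. ∎

We denote the law of $X$ by $\mathcal N_{f_0}$. Conversely, if a Gaussian measure on $H^{-\alpha}$ has variances $\mathcal V(\psi)$, then $\mathcal V(\psi)\lesssim\|\psi\|_{H^\alpha}^2$. An estimate of the type in Theorem 4 is therefore necessary for the result that follows.

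## 5. A Bernstein–von Mises theorem in $H^{-\alpha}$

Let $\bar f=E^\Pi[f|Y]$. Let $d_{BL}$ be the bounded Lipschitz metric for weak convergence of laws on $H^{-\alpha}$.

**Theorem 6.** *Assume Condition B and let $\alpha>\kappa+d/2$. Then, as $\varepsilon\to0$,*
$$\big\|\mathcal L\big(\varepsilon^{-1}(f-\bar f)\,|\,Y\big)-\mathcal L(X_J)\big\|_{TV}=o_P(1),\tag{7}$$
$$d_{BL}\big(\mathcal L(\varepsilon^{-1}(f-\bar f)\,|\,Y),\ \mathcal N_{f_0}\big)=o_P(1).\tag{8}$$
*The posterior mean attains the information bound: under $P_{f_0}$, $\varepsilon^{-1}(\bar f-f_0)$ converges in law to $\mathcal N_{f_0}$ in $H^{-\alpha}$.*

### 5.1. Consequences for uncertainty quantification

Let $\mathsf n(h)$ be either $\|h\|_{H^{-\alpha}}$ or $|\langle h,\psi\rangle|$, where $\psi\in H^\alpha$ does not vanish identically on $\mathcal O$. Fix a level $0<a<1$. Let $R_\varepsilon$ be the posterior $a$-quantile of $\mathsf n(f-\bar f)$, and put $C_\varepsilon=\{f:\mathsf n(f-\bar f)\le R_\varepsilon\}$.

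**Corollary 7.** *Under the hypotheses of Theorem 6, $P_{f_0}(f_0\in C_\varepsilon)\to a$. Moreover $R_\varepsilon/\varepsilon$ converges in probability to the $a$-quantile of $\mathsf n(X)$.*

## 6. Proofs

### 6.1. Proof of Theorem 4

All constants are uniform in $f_0\in\mathcal K$ and $h\in L^\infty_{\mathcal O}$.

**Step I: Products of solutions.**

Let $\mathcal U=\mathcal U(f_0)$ be the space of smooth complex solutions of $f_0u_{tt}=\Delta u$ on $[0,T]\times\bar\Omega$ that vanish near $t=0$. Define
$$\mathcal B_h(u,v)=\int_0^T\!\!\int_\Omega h(x)\,u_t(t,x)\,v_t(T-t,x)\,dx\,dt,\qquad\|h\|_{\mathcal U}=\sup_{u,v\in\mathcal U\setminus\{0\}}\frac{|\mathcal B_h(u,v)|}{\|u\|_{C^k}\|v\|_{C^k}}.$$
Section 7.2 shows that each $u\in\mathcal U$ is a superposition of the waves (1), and deduces
$$\|h\|_{\mathcal U}\lesssim\|\mathbb Ih\|_{\mathbb H}.\tag{9}$$
It therefore suffices to prove
$$\|h\|_{H^{-\kappa}}\lesssim\|h\|_{\mathcal U}.\tag{10}$$

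**Step II: A weighted wave packet norm.**

For $a\in\mathcal S$, $y,\eta\in\mathbb R^d$ and $\mu>0$, set
$$\Phi^\mu_{y,\eta}[a](x)=\mu^de^{i\eta\cdot(x-y)}a(\mu(x-y)).$$
We call $a$ the profile of this packet and $\omega=c(y)|\eta|$ its frequency. Note that
$$\Phi^{\sigma\mu}_{y,\eta}[a]=\Phi^\mu_{y,\eta}[\sigma^da(\sigma\,\cdot)].\tag{11}$$
Call $(\mu,y,\eta)$ *admissible* if $\mu\ge1$ and $\mu^2\le\omega\le4\mu^2$. With $g(z)=e^{-|z|^2/2}$ and $\beta>0$, define
$$[h]_\beta=\sup_{\text{admissible}}\omega^{-\beta}\,|\langle h,\Phi^\mu_{y,\eta}[g]\rangle|.$$
This is finite because $h$ is bounded.

**Lemma 8.** *For each $K\ge1$ there is a continuous seminorm $\nu$ on $\mathcal S$ with the following property. Given $\beta,N>0$ and a bounded subset of $\mathcal S$, there is $\mu_0$ such that*
$$|\langle h,\Phi^\mu_{y,\eta}[a]\rangle|\le\nu(a)\,\omega^\beta[h]_\beta+\mu^{-1}\|h\|_{H^{-N}}$$
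*whenever $a$ lies in that subset, $\mu\ge\mu_0$ and $K^{-1}\le\omega/\mu^2\le K$.*

It is important that $\nu$ does not depend on $\beta$ or $N$.

*Proof.* By (11) we may assume $\omega=2\mu^2$, at the cost of replacing $\nu$ by its supremum over a compact set of dilations. Fourier inversion gives
$$a(z)=\iint W(z',\zeta)\,e^{i\zeta\cdot(z-z')}g(z-z')\,dz'd\zeta,$$
where $W(z',\zeta)=(2\pi)^{-d}\|g\|_{L^2}^{-2}\int a(z)e^{-i\zeta\cdot(z-z')}g(z-z')\,dz$. The map $a\mapsto W$ is continuous from $\mathcal S(\mathbb R^d)$ to $\mathcal S(\mathbb R^{2d})$. Therefore
$$\Phi^\mu_{y,\eta}[a]=\iint W(z',\zeta)\,e^{i\eta\cdot z'/\mu}\,\Phi^\mu_{y+z'/\mu,\ \eta+\mu\zeta}[g]\,dz'd\zeta.$$

If $|z'|+|\zeta|\le\mu^{1/2}$, the packet in the integrand has frequency $\omega'=\omega(1+O(\mu^{-1/2}))$. For large $\mu$ it is admissible and $(\omega')^\beta\le2\omega^\beta$. This region contributes at most $2\|W\|_{L^1}\omega^\beta[h]_\beta$.

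The $H^N$-norm of the packet in the integrand grows at most polynomially in $\mu$ and $|\zeta|$. Since $W$ decays rapidly, the remaining region contributes $O(\mu^{-\infty})\|h\|_{H^{-N}}$. ∎

**Step III: Solutions concentrated on a ray.**

Consider the compact set of parameters
$$f_0\in\mathcal K,\qquad y\in\bar\Omega,\qquad c(y)|\xi_0|=1,\qquad\tfrac12\le\sigma\le2.$$
Let $(x(t),\xi(t))$ be the ray through $(y,\xi_0)$ at $t=0$. All bounds and limits in Steps III–V are uniform in these parameters. The next lemma is the classical Gaussian beam construction [10, 20], which remains valid through caustics.

**Lemma 9.** *For $\mu\ge1$ there is $u\in\mathcal U$ with $\|u\|_{C^k}\lesssim\mu^{2k}$ such that, for $|t|\le T/2$ and $x\in\bar\Omega$,*
$$u_t(T/2+t,x)=\mu^2e^{i\mu^2\xi(t)\cdot(x-x(t))}\,b\big(t,\mu(x-x(t))\big)+O(\mu^{-\infty}).$$
*The error bound holds for all derivatives. The profiles $b(t,\cdot)$ and $\partial_tb(t,\cdot)$ are bounded in $\mathcal S$, and $b(0,\cdot)\to\sigma^{d/2}e^{-\sigma^2|\cdot|^2/4}$ in $\mathcal S$ as $\mu\to\infty$.*

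*Proof.* Put $z=\mu(x-x(t))$ and $\tilde u=e^{i\mu\xi(t)\cdot z}a(t,z)$. On the amplitude $a$, the operator $\partial_t^2-c^2\Delta$ acts as
$$(-i\mu^2+\mu\mathcal D+\partial_t)^2-c^2(x(t)+z/\mu)\,(i\mu^2\xi+\mu\nabla_z)^2,\qquad\mathcal D=i\dot\xi\cdot z-\dot x\cdot\nabla_z.$$
Expand $c^2$ about $x(t)$. The coefficients of $\mu^4$ and $\mu^3$ are
$$c^2|\xi|^2-1\qquad\text{and}\qquad(2\dot\xi+|\xi|^2\nabla c^2)\cdot z+2i(\dot x-c^2\xi)\cdot\nabla_z.$$
Both vanish by (3). The coefficient of $\mu^2$ is $-2i\partial_t+Q(t)$, where
$$Q(t)=\mathcal D^2-c^2\Delta_z-2i(z\cdot\nabla c^2)\,\xi\cdot\nabla_z+\tfrac12|\xi|^2\,\nabla^2c^2[z,z].$$
Up to a scalar, $Q(t)$ is the Weyl quantisation of a real quadratic form. The propagator of $2i\partial_ta=Q(t)a$ is therefore a scalar multiple of a metaplectic operator [10, Ch. 3]. It is bounded on $\mathcal S$, uniformly in $|t|\le T/2$ and in the parameters.

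We can thus solve successively for the terms of $a\sim\sum_j\mu^{-j}a_j$. We take $a_0(0,z)=\sigma^{d/2}e^{-\sigma^2|z|^2/4}$ and $a_j(0,\cdot)=0$ for $j\ge1$. Set $a=\sum_j\mu^{-j}a_j1\{\mu\ge M_j\}$, with $M_0=1$ and $M_j$ increasing sufficiently fast. Then $a$ and its time derivatives are bounded in $\mathcal S$, $a-a_0=O(\mu^{-1})$, and $(\partial_t^2-c^2\Delta)\tilde u=O(\mu^{-\infty})$ with all derivatives.

It remains to correct $\tilde u$. Since $T/2>T_0$, the point $x(t)$ stays at a positive distance from $\bar\Omega$ for $t$ in a fixed interval $[-T/2,t_*]$. Let $\chi(t)$ be smooth, vanish near $-T/2$, and equal $1$ for $t\ge t_*$. Near $\bar\Omega$, both $(1-\chi)\tilde u$ and $(\partial_t^2-c^2\Delta)(\chi\tilde u)$ are $O(\mu^{-\infty})$. Cut off the latter function outside a small neighbourhood of $\bar\Omega$, and solve the wave equation on $\mathbb R^d$ with this source and zero data at $t=-T/2$. By energy estimates the solution $e$ is $O(\mu^{-\infty})$ with all derivatives.

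Now take $u(T/2+t,\cdot)=i(\chi\tilde u-e)(t,\cdot)$. The claim holds with $b=a+i\mu^{-1}\mathcal Da+i\mu^{-2}\partial_ta$. ∎

**Step IV: Self-intersections of rays.**

Put $\Gamma(t)=x(t)-x(-t)$.

**Lemma 10.** *There are $t_1\in(0,T/2)$, $\delta_0>0$ and $q\in(0,1)$ such that:*

*(i) $|\Gamma(t)|\ge\delta_0|t|$ for $|t|\le t_1$;*

*(ii) if $t_1\le|t|\le T/2$ and $|\Gamma(t)|\le\delta_0$, then $\delta_0\le c(x(t))|\xi(t)+\xi(-t)|\le2q$;*

*(iii) $\mu\int_{-T/2}^{T/2}(1+\mu|\Gamma(t)|)^{-2}dt\lesssim1$ for $\mu\ge1$.*

*Proof.* Part (i) follows from $|\dot\Gamma(0)|=2c(y)$.

Suppose $\Gamma(t)=0$ with $t\ne0$. Then $\xi(t)$ and $\xi(-t)$ both have length $1/c(x(t))$. If they were equal, the ray would be periodic and would return to $y$ at arbitrarily large times, contradicting $T_0<\infty$. If they were opposite, the rays $\tau\mapsto(x(\tau),\xi(\tau))$ and $\tau\mapsto(x(-\tau),-\xi(-\tau))$ would agree at $\tau=t$. They would then agree at $\tau=0$, forcing $\xi_0=0$. Hence
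$$0<c(x(t))|\xi(t)+\xi(-t)|<2,$$
and (ii) follows by compactness.

At every zero of $\Gamma$, including $t=0$, we have $\dot\Gamma(t)=c^2(\xi(t)+\xi(-t))\ne0$. By compactness $|\Gamma|+|\dot\Gamma|\gtrsim1$. As $\dot\Gamma$ and $\ddot\Gamma$ are bounded, $[-T/2,T/2]$ splits into boundedly many intervals, on each of which either $|\Gamma|\gtrsim1$ or $\mathbf e\cdot\dot\Gamma\gtrsim1$ for a fixed unit vector $\mathbf e$. In the first case the bound in (iii) is immediate. In the second it follows by using $\mathbf e\cdot\Gamma$ as the variable of integration. ∎

**Step V: The triangular estimate.**

We show that there is $\beta$ such that, for every $N$,
$$[h]_\beta\le C_N\big(\|h\|_{\mathcal U}+\|h\|_{H^{-N}}\big).\tag{12}$$

Fix an admissible triple $(\mu',y,\eta)$ of frequency $\omega$, and put $\mu=(\omega/2)^{1/2}$. Let $\mu_0$ be large, to be chosen last. If $\mu\le\mu_0$, then $|\langle h,\Phi^{\mu'}_{y,\eta}[g]\rangle|\lesssim\|h\|_{H^{-N}}$. The same bound holds if $y\notin\bar\Omega$, by Gaussian decay near the support of $h$.

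In the remaining case put $\xi_0=\eta/\omega$ and $\sigma=\mu'/\mu\in[\frac12,2]$, and take $u$ from Lemma 9. Then
$$\mu^{d-3}\mathcal B_h(u,u)=\mu\int_{-T/2}^{T/2}\langle h,\Psi_t\rangle\,dt+O(\|h\|_{H^{-N}}),\tag{13}$$
where
$$\Psi_t(x)=\mu^d\prod_\pm e^{i\mu^2\xi(\pm t)\cdot(x-x(\pm t))}\,b\big(\pm t,\mu(x-x(\pm t))\big).$$
The left side of (13) is $O(\mu^{4k+d})\|h\|_{\mathcal U}$.

We use one elementary fact. For $a,a'$ in a bounded subset of $\mathcal S$, every Schwartz seminorm of $a(\cdot)\,a'(\cdot+v)$ is $O((1+|v|)^{-n})$ for all $n$. This follows from $1+|v|\le(1+|z|)(1+|z+v|)$.

*A: Times $|t|\le t_1$.* Substitute $t=\tau/\mu$ and recall that $\eta=2\mu^2\xi_0$. We obtain $\mu\int_{|t|\le t_1}\Psi_t\,dt=\Phi^\mu_{y,\eta}[a_\mu]$, where
$$a_\mu(z)=\int_{|\tau|\le\mu t_1}e^{i\mu(\xi(t)+\xi(-t)-2\xi_0)\cdot z-i\mu^2\vartheta(t)}\prod_\pm b\big(\pm t,\,z-\mu(x(\pm t)-y)\big)\,d\tau$$
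and $\vartheta(t)=\sum_\pm\xi(\pm t)\cdot(x(\pm t)-y)$.

The coefficient of $z$ in the phase is $O(\tau^2/\mu)$. The centres of the two profiles are $O(|\tau|)$, and by Lemma 10(i) they are at least $\delta_0|\tau|$ apart. Hence every Schwartz seminorm of the integrand is $O((1+|\tau|)^{-2})$, uniformly in $\mu$.

The function $\vartheta$ is even and vanishes at $0$, so $\mu^2\vartheta(\tau/\mu)\to\vartheta_0\tau^2$ with $\vartheta_0=\vartheta''(0)/2$. Also $\mu(x(\pm t)-y)\to\pm\tau\dot x(0)$, where $|\dot x(0)|=c(y)$. By dominated convergence and the parallelogram law,
$$a_\mu\to A\,\sigma^dg(\sigma\,\cdot)\ \text{ in }\mathcal S,\qquad A=\int_{\mathbb R}e^{-(\sigma^2c(y)^2/2+i\vartheta_0)\tau^2}d\tau.$$
Here $|A|=\sqrt\pi\,|\sigma^2c(y)^2/2+i\vartheta_0|^{-1/2}\ge A_0$ for a fixed $A_0>0$. Apply (11) to the limit and Lemma 8 to the difference $a_\mu-A\sigma^dg(\sigma\,\cdot)$. This gives
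$$\Big|\mu\int_{|t|\le t_1}\langle h,\Psi_t\rangle\,dt-A\langle h,\Phi^{\mu'}_{y,\eta}[g]\rangle\Big|\le o(1)\,\omega^\beta[h]_\beta+\|h\|_{H^{-N}}\tag{14}$$
as $\mu\to\infty$.

*B: Times $|t|>t_1$.* Up to a constant of modulus one,
$$\Psi_t=\Phi^\mu_{x(t),\ \mu^2(\xi(t)+\xi(-t))}\big[\,b(t,\cdot)\,b(-t,\cdot+\mu\Gamma(t))\,\big].$$
If $|\Gamma(t)|>\delta_0$, this is $O(\mu^{-\infty})$ in $H^N$. Otherwise its frequency lies in $[\delta_0\mu^2,q\omega]$ by Lemma 10(ii), and its profile has seminorm $\nu\lesssim(1+\mu|\Gamma(t)|)^{-2}$. Lemmas 8 and 10(iii) give, for large $\mu$,
$$\mu\int_{t_1<|t|\le T/2}|\langle h,\Psi_t\rangle|\,dt\le C_1q^\beta\omega^\beta[h]_\beta+C_N\|h\|_{H^{-N}},\tag{15}$$
where $C_1$ is independent of $\beta$ and $N$.

*C: Absorption.* Choose $\beta\ge2k+d/2$ so large that $C_1q^\beta\le A_0/4$. Given $N$, choose $\mu_0$ so large that (14) and (15) hold for $\mu\ge\mu_0$, with the $o(1)$ term at most $A_0/4$. Divide (13)–(15) by $A_0\omega^\beta$. For every admissible triple we obtain
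$$\omega^{-\beta}|\langle h,\Phi^{\mu'}_{y,\eta}[g]\rangle|\le\tfrac12[h]_\beta+C_N\big(\|h\|_{\mathcal U}+\|h\|_{H^{-N}}\big).$$
Taking the supremum and using $[h]_\beta<\infty$ proves (12).

**Step VI: Removal of the weak norm.**

Set $\kappa=\beta+d$ and $N=\kappa+1$. For $a\in C_c^\infty$ with $\int a=1$,
$$e^{i\eta\cdot x}=\int e^{i\eta\cdot y}\,\Phi^\mu_{y,\eta}[a](x)\,dy.$$
Take $\mu=|\eta|^{1/2}$ and pair with $h$. Only a bounded set of $y$ contributes, so Lemma 8 gives
$$|\hat h(\eta)|\lesssim(1+|\eta|)^\beta\big([h]_\beta+\|h\|_{H^{-N}}\big)$$
for large $|\eta|$. For bounded $\eta$ this holds by the compact support of $h$. Together with (12),
$$\|h\|_{H^{-\kappa}}\lesssim\|h\|_{\mathcal U}+\|h\|_{H^{-\kappa-1}}.\tag{16}$$

Suppose (10) fails. Then there are $f_n\to f_0$ in $\mathcal K$ and $h_n\in L^\infty_{\mathcal O}$ with $\|h_n\|_{H^{-\kappa}}=1$ and $\|h_n\|_{\mathcal U(f_n)}\to0$. By Rellich's theorem, a subsequence converges in $H^{-\kappa-1}$ to some $h$ supported in $\bar{\mathcal O}$. By (16), $h\ne0$.

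Let $\varphi,\varphi'$ be harmonic on $\mathbb R^d$. Lemma 11 in Section 7.3 provides $v^\varphi,v^{\varphi'}\in\mathcal U(f_0)$ equal to $\varphi,\varphi'$ for $t\ge T/2$. Put $u=\int_0^tv^\varphi$ and $v=v^{\varphi'}$. Since $v_t(T-t)=0$ for $t\le T/2$,
$$\int_0^Tu_t(t)\,v_t(T-t)\,dt=\varphi\varphi'.$$

Add to $u$ the solution of $f_ne_{tt}-\Delta e=(f_0-f_n)u_{tt}$ on $\mathbb R^d$ with zero initial data, and correct $v$ in the same way. This gives $u_n,v_n\in\mathcal U(f_n)$ converging to $u,v$ in $C^\infty$. Hence
$$\langle h,\varphi\varphi'\rangle=\lim_n\mathcal B_{h_n}(u_n,v_n)=0.$$
Following [7], take $\varphi,\varphi'=e^{(i\eta\pm\eta')\cdot x/2}$ with $\eta'\perp\eta$ and $|\eta'|=|\eta|$. Their product is $e^{i\eta\cdot x}$, so $h=0$. This contradiction proves (10) and Theorem 4. ∎

### 6.2. Proof of Theorem 1

**Step I: Local stability.** Put $h=f-f_0$. We claim that
$$\|h\|_{\mathcal U}\lesssim\delta(f,f_0)+\|h\|_\infty^2.\tag{17}$$
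For the data $G$, this follows from (9) and Proposition 3.

For the Dirichlet-to-Neumann map, take $u,v\in\mathcal U$. Let $e$ solve $fe_{tt}-\Delta e=-hu_{tt}$ in $\Omega$ with zero initial and boundary values. Then $\partial_ne=(\Lambda_f-\Lambda_{f_0})(u|_\Sigma)$ and $f_0e_{tt}-\Delta e=-h(u+e)_{tt}$. Multiply the last equation by $v(T-t)$ and integrate by parts to get
$$\int_0^T\!\!\int_\Sigma v(T-t)\,\partial_ne(t)=\mathcal B_h(u,v)+\mathcal B_h(e,v).$$
The energy estimate (20) gives $\|e_t\|_{L^2}\lesssim\|h\|_\infty\|u\|_{C^2}$, and (17) follows.

For $0<\theta<(s-d/2)/(s+\kappa)$, interpolation and the bound on $\|h\|_{H^s}$ give $\|h\|_\infty\lesssim\|h\|_{H^{-\kappa}}^\theta$. Since $s>\kappa+d$, we may take $\theta>1/2$. By (10) and (17),
$$\|h\|_{H^{-\kappa}}\lesssim\delta(f,f_0)+\|h\|_{H^{-\kappa}}^{2\theta}.$$
This proves (4) whenever $\|h\|_{H^{-\kappa}}\le r_0$, for some fixed $r_0>0$.

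**Step II: Uniqueness.** Suppose $\delta(f,f_0)=0$, and take $v^\varphi\in\mathcal U(f_0)$ from Lemma 11. There is a solution $v\in C^\infty([0,T];H^2(\Omega))$ of $fv_{tt}=\Delta v$ that vanishes near $t=0$ and has the same Cauchy data on $\Sigma$ as $v^\varphi$. If $\Lambda_f=\Lambda_{f_0}$ this holds by definition. If $G(f)=G(f_0)$ it is shown in Section 7.2.

The energy identity
$$\tfrac12\int_\Omega\big(f|v_{tt}|^2+|\nabla v_t|^2\big)(t)=\operatorname{Re}\int_0^t\!\!\int_\Sigma\overline{v_{tt}}\,\partial_nv_t$$
shows that the left side depends only on the Cauchy data. It therefore vanishes for $t\ge T/2$, as it does for $v^\varphi$. Thus $v(T)$ is harmonic with boundary value $\varphi$, so $v(T)=\varphi$.

For harmonic $\varphi'$, Green's formula gives
$$\frac{d^2}{dt^2}\int_\Omega fv\varphi'=\int_\Sigma(\varphi'\partial_nv-v\,\partial_n\varphi')=\frac{d^2}{dt^2}\int_\Omega f_0v^\varphi\varphi'.$$
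Integrating twice yields $\int(f-f_0)\varphi\varphi'=0$. The exponentials used above now give $f=f_0$.

**Step III: Compactness.** The set of $(f,f_0)\in\mathcal F\times\mathcal K$ with $\|f-f_0\|_{H^{-\kappa}}\ge r_0$ is compact for the uniform norm. On it, $\delta$ is continuous by Section 7.1 and positive by Step II, hence bounded below. This proves (4) in general. The Hölder estimate follows from the interpolation inequality in Step I. ∎

### 6.3. Proofs of Theorems 2 and 6

Let $f_J-1$ be the level $J$ wavelet projection of $f_0-1$. It belongs to $V_J$ for large $J$. Since $f_0$ is smooth and $S\ge4s$,
$$\|f_J-f_0\|_\infty\lesssim2^{-JS}\lesssim\varepsilon^2,\qquad\|f_J-f_0\|_{H^s}\to0.$$
In particular $f_J\in\mathcal F_J$ for small $\varepsilon$. Put
$$L=\log^2(1/\varepsilon),\qquad r=8L\sqrt D\,\varepsilon,\qquad\bar r=2^{J(\kappa+d/2)}r.$$
Condition B implies
$$\frac{r\bar r^2}{\varepsilon^2}\lesssim L^3\varepsilon\,2^{J(2\kappa+5d/2)}\to0,\qquad\bar r^2=o(r),\qquad2^{J(s+\kappa)}r\to0.\tag{18}$$

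**Step I: Localisation.** Write $\rho(f)=\|G(f)-G(f_0)\|_{\mathbb H}$, which is bounded on $\mathcal F$. Apply the Gaussian bound (24) to the $O(\log(1/\varepsilon))$ sets $\{\rho\le2^i\varepsilon\}$, $i\ge0$. By Markov's inequality, with probability tending to one,
$$|\mathbb W(G(f)-G(f_0))|\le L\sqrt D\,(\rho(f)+\varepsilon)\qquad\text{for all }f\in\mathcal F_J.$$
On this event, (6) gives $\ell(f)-\ell(f_0)\le-16L^2D$ whenever $\rho(f)>r$.

By convexity, the set $(1-\varepsilon)f_J+\varepsilon\mathcal F_J$ lies in $\mathcal F_J$, and it has prior mass $\gtrsim\varepsilon^D$. On it $\rho\lesssim\varepsilon$, so $\ell(f)-\ell(f_0)\ge-CL\sqrt D$. Hence, with probability tending to one,
$$\Pi(\rho>r\,|\,Y)\le e^{-L^2D}.\tag{19}$$

If $f\in\mathcal F_J$ and $\rho(f)\le r$, then Theorem 1 and (5) give $\|f-f_J\|_\infty\lesssim\bar r$. This proves Theorem 2. By Proposition 3 and (18), every such $f$ lies in the ellipsoid
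$$\mathcal E=\{f_J+h:\ h\in V_J,\ \|\mathbb Ih\|_{\mathbb H}\le2r\}.$$
On $\mathcal E$, Theorem 4, (5) and (18) give $\|h\|_\infty\lesssim\bar r$ and $\|h\|_{H^s}=o(1)$. Therefore $\mathcal E\subset\mathcal F_J$ for small $\varepsilon$, and the prior density is constant on $\mathcal E$ up to a factor $1+o(1)$.

**Step II: Expansion of the likelihood.** On $\mathcal E$ write $G(f_J+h)-G(f_0)=\mathbb Ih+R(h)$. By Proposition 3, $R$ is Lipschitz for the uniform norm and $\|R(h)\|_{\mathbb H}\lesssim\bar r^2$. From (6) and (24),
$$\sup_{\mathcal E}\Big|\ell(f_J+h)-\ell(f_0)-\frac{\mathbb W(\mathbb Ih)}\varepsilon+\frac{\|\mathbb Ih\|_{\mathbb H}^2}{2\varepsilon^2}\Big|=O_P\Big(\frac{r\bar r^2}{\varepsilon^2}\Big)=o_P(1).$$
Completing the square identifies the quadratic approximation with the Gaussian law $\mathcal Q$ of $\tilde f+\varepsilon X_J$ given $Y$, where
$$\tilde f=f_J+\varepsilon\sum_{j\le D}\mathbb W(\mathbb Ie_j)\,e_j.$$
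Markov's inequality gives $E\mathcal Q(\mathcal E^c)\le2D\varepsilon^2/(2r)^2\to0$. Both $\mathcal Q$ and the posterior thus give mass $1-o_P(1)$ to $\mathcal E$. It follows that their density ratio is $1+o_P(1)$ uniformly on $\mathcal E$, and that $\|\Pi(\cdot|Y)-\mathcal Q\|_{TV}=o_P(1)$.

**Step III: The posterior mean.** For a unit vector $v\in\mathbb I(V_J)$, the variable $\varepsilon^{-1}\langle\mathbb I(f-\tilde f),v\rangle_{\mathbb H}$ is standard normal under $\mathcal Q$. On $\mathcal F_J$ it is $O_P(1/\varepsilon)$, uniformly in $f$ and $v$. Split its posterior expectation over $\mathcal E$ and $\mathcal E^c$. Step II, the Cauchy–Schwarz inequality and (19) bound that expectation in absolute value by
$$o_P(1)+\mathcal Q(\mathcal E^c)^{1/2}+O_P\big(\varepsilon^{-1}e^{-L^2D}\big)=o_P(1),$$
uniformly in $v$. Thus $\|\mathbb I(\bar f-\tilde f)\|_{\mathbb H}=o_P(\varepsilon)$. Moving the centre of $\mathcal Q$ from $\tilde f$ to $\bar f$ therefore changes it by $o_P(1)$ in total variation. This proves (7).

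**Step IV: Convergence in function space.** Statement (8) follows from (7) and Proposition 5. By Theorem 4, $\|\bar f-\tilde f\|_{H^{-\alpha}}=o_P(\varepsilon)$. Consequently
$$\varepsilon^{-1}(\bar f-f_0)=\sum_{j\ge1}\mathbb W(\mathbb Ie_j)\,e_j+o_P(1)\qquad\text{in }H^{-\alpha},$$
and the series has law $\mathcal N_{f_0}$. ∎

### 6.4. Proof of Corollary 7

The variable $\mathsf n(X)^2$ is a non-trivial weighted sum of independent $\chi_1^2$ variables. Its distribution function is therefore continuous and strictly increasing on $[0,\infty)$. By (8), $R_\varepsilon/\varepsilon$ converges in probability to the $a$-quantile of $\mathsf n(X)$. Since $\varepsilon^{-1}\mathsf n(\bar f-f_0)$ converges in law to $\mathsf n(X)$, the coverage statement follows from Slutsky's lemma. ∎

## 7. Appendix

### 7.1. Some properties of the forward map

Consider $fe_{tt}-\Delta e=F$ with zero initial data, on $\mathbb R^d$, or on $\Omega$ or its exterior with zero Dirichlet data. If $F\in C^\infty([0,T];L^2)$ vanishes near $t=0$, there is a unique solution in $C^\infty([0,T];H^2)$. The energy identity and elliptic regularity give
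$$\sup_t\|e_t\|_{L^2}\lesssim\|F\|_{L^1_tL^2_x},\qquad\sup_t\|e\|_{H^2}\lesssim\|F_t\|_{L^1_tL^2_x}.\tag{20}$$
The constants depend on $f$ only through its upper and lower bounds. Lifting the boundary data and applying (20) to time derivatives and differences of solutions gives $\|\Lambda_f-\Lambda_{f_0}\|_*\lesssim\|f-f_0\|_\infty$.

*Proof of Proposition 3.* Take Laplace transforms in time along $\operatorname{Re}\lambda=1$, denoted by hats in this appendix. The identity
$$\operatorname{Re}\Big(\bar\lambda\int\bar v\,(-\Delta+\lambda^2f)v\Big)=\int\big(|\nabla v|^2+|\lambda|^2f|v|^2\big)$$
shows that $R_f=(-\Delta+\lambda^2f)^{-1}$ exists on $L^2(\mathbb R^d)$ and has norm $\lesssim|\lambda|^{-1}$.

Let $E_p$ be the Green function of $-\Delta+\lambda^2$ with pole $p\in\Sigma$. Its expression through the Bessel function $K_{d/2-1}$ gives $|E_p|\lesssim|\lambda|^{(d-3)/2}$ on $\bar{\mathcal O}$. We have $\hat u_f=\hat wU_f$, where
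$$U_f(\cdot,p)=E_p-\lambda^2R_f[(f-1)E_p],\qquad U_f-U_{f_0}=-\lambda^2R_f[(f-f_0)U_{f_0}].$$
Therefore, in $L^2(\bar{\mathcal O})$ and uniformly in $p$,
$$\|U_f\|\lesssim|\lambda|^{(d-1)/2},\qquad\|U_f-U_{f_0}\|\lesssim|\lambda|^{(d+1)/2}\|f-f_0\|_\infty.$$

For $F\in L^2$ supported in $\bar{\mathcal O}$, the resolvent identity and the symmetry of $R_f$ give $(R_fF)(p')=\int F\,U_f(\cdot,p')$. Hence
$$\widehat{G(f)}-\widehat{G(f_0)}=-\hat w\lambda^2\int(f-f_0)\,U_f(\cdot,p')\,U_{f_0}(\cdot,p).$$
Define the score operator by
$$\widehat{\mathbb Ih}=-\hat w\lambda^2\int h\,U_{f_0}(\cdot,p')\,U_{f_0}(\cdot,p).\tag{21}$$
Since $|\hat w|\lesssim|\lambda|^{-m-1}\le|\lambda|^{-d-3}$, the transforms of the three quantities in the proposition are bounded by $C|\lambda|^{-1}$ times $\|f-f_0\|_\infty$, $\|h\|_\infty$ and $\|f-f_0\|_\infty^2$, respectively. Plancherel's theorem and restriction to $(0,T)$ complete the proof. Taking $f_0=1$ also shows that $G(f)\in\mathbb H$. ∎

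### 7.2. Solutions as superpositions of point sources

Let $u\in\mathcal U$. Extend it outside $\Omega$ by the solution of the free wave equation with the same Dirichlet data and zero initial data. The extension solves $f_0u_{tt}-\Delta u=j\,\delta_\Sigma$, where $j$ is the jump of the normal derivative. Lifting the boundary data and applying (20) gives $\|\partial_t^{m+1}j\|_{L^2}\lesssim\|u\|_{C^{m+4}}$.

Differentiating $j=w*\gamma_u$ a total of $m+1$ times gives a Volterra equation of the second kind for $\gamma_u$, with leading coefficient $m!\,w_0(0)\ne0$. It has a solution with $\|\gamma_u\|_{L^2((0,T)\times\Sigma)}\lesssim\|u\|_{C^k}$. By uniqueness for the wave equation, for $t<T$,
$$u(\cdot,x)=\int_\Sigma u_{f_0}(\cdot,x;p)*\gamma_u(\cdot,p)\,dp.\tag{22}$$

Now $\mathcal B_h(u,v)=\int h\,(u_t*v_t)(T)\,dx$. Extend $\gamma_u,\gamma_v$ by zero, and compare Laplace transforms using (21) and (22). This gives
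$$\mathcal B_h(u,v)=-\int_\Sigma\!\int_\Sigma\big(w*\gamma_u(\cdot,p)*\gamma_v(\cdot,p')*\mathbb Ih(\cdot,p',p)\big)(T)\,dp\,dp'.\tag{23}$$
All factors vanish for negative times, so only their values on $(0,T)$ enter. The Cauchy–Schwarz inequality proves (9).

Finally suppose $G(f)=G(f_0)$. Let $e$ solve $fe_{tt}-\Delta e=-(f-f_0)u_{tt}$ on $\mathbb R^d$ with zero initial data. By (22), its trace on $\Sigma$ is $\int_\Sigma(G(f)-G(f_0))*\gamma_u\,dp=0$. Uniqueness for the exterior Dirichlet problem gives $e=0$ outside $\Omega$. As $e(t)\in H^2$, both of its Cauchy data on $\Sigma$ vanish. Thus $u+e$ solves the equation with coefficient $f$ in $\Omega$ and has the Cauchy data of $u$, as required in Section 6.2.

### 7.3. Steering waves to harmonic functions

We use the geometric control theorem [2, 21] in the following form. Let $f_0$ be smooth and positive on a flat torus, and let $W$ be an open set that every ray meets at some time in $(0,T_1)$. Then every state in $H^1\times L^2$ equals $(v,v_t)(T_1)$ for a solution of $f_0v_{tt}-\Delta v=F$ with zero initial data and some $F\in L^2((0,T_1)\times W)$.

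**Lemma 11.** *Under Condition A, for every harmonic $\varphi$ on $\mathbb R^d$ there is $v^\varphi\in\mathcal U$ with $v^\varphi(t)=\varphi$ for $t\ge T/2$.*

*Proof.* Fix $T_0<T_1<T/2$. By compactness, there is a bounded open $\Omega'\supset\bar\Omega$ whose closure contains no ray segment of duration $T_1$. Place $\overline{\Omega'}$ in a large torus and let $W$ be its complement.

Steer the zero state to a smooth state that equals $(\varphi,0)$ on $\Omega'$. Restrict the solution to $\Omega'$, and extend it by $0$ for $t<0$ and by $\varphi$ for $t>T_1$. This is a weak solution on $\mathbb R\times\Omega'$. Convolve it in time with a mollifier supported in $(0,T/2-T_1)$. The result is smooth in $t$, and then smooth in $x$ by interior elliptic regularity. It has the required properties. ∎

### 7.4. A bound for Gaussian suprema

Let $R$ be a Lipschitz map into $\mathbb H$, defined on a bounded subset of a $D$-dimensional normed space. Suppose $\|R\|_{\mathbb H}\le\varrho$, where $\varepsilon^2\le\varrho\lesssim1$. For small $\gamma$, the range of $R$ is covered by $(C/\gamma)^D$ balls of radius $\gamma$. Dudley's inequality [11, Theorem 2.3.7] then gives
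$$E\sup|\mathbb W(R)|\lesssim\varrho\sqrt{D\log(1/\varepsilon)}.\tag{24}$$
The constant depends only on the Lipschitz constant and the diameter of the set.
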